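\documentclass[10pt]{amsart}

\usepackage{amsmath, amssymb, amsthm}
\usepackage{enumerate}

\newtheorem{theorem}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{examp}{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Om}{\Omega}
\newcommand{\p}{\partial}
\newcommand{\s}{\sigma}
\newcommand{\e}{\varepsilon}
\newcommand{\di}{\,\mathrm{d}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\DeclareMathOperator{\dv}{div}

\numberwithin{equation}{section}

\title[Cosserat eigenvalues and the inf-sup constant]
{Sharp bounds for sums of Cosserat eigenvalues and for the inf-sup
constant of the divergence on bounded domains}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 35P15; Secondary 35Q35, 30G35}

\begin{document}

\begin{abstract}
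We consider the Cosserat spectrum of a bounded domain in $\R^d$, whose
lowest point is the square of the inf-sup constant of the divergence.
We prove that, for every $k$, the sum of the first $k$ Cosserat
eigenvalues is largest for the ball. No assumption is made on the
boundary. In particular, the inf-sup constant never exceeds
$d^{-1/2}$, and only the ball attains this value.
\end{abstract}

\maketitle

\section{Introduction}

The inf-sup constant of the divergence on a bounded domain
$\Om\subset\R^d$, also known as the LBB constant, is the number
\begin{equation}\label{1.1}
\beta(\Om):=\inf_{p}\,\sup_{v}
\frac{\int_\Om p\dv v\di x}{\|p\|\,\|\nabla v\|}.
\end{equation}
Here $p$ runs over the nonzero functions in $L^2(\Om)$ with zero mean,
and $v$ over the nonzero fields in $H^1_0(\Om;\R^d)$. This constant
controls the pressure in the Stokes problem and the convergence of
Uzawa's algorithm. Its square is the bottom of the spectrum of an
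eigenvalue problem of elasticity introduced by E.~and F.~Cosserat
\cite{cos}. We refer to \cite{cd,cro,mik} for both aspects of the
subject.

Since $\beta$ depends only on the shape of the domain, one may ask
which shape makes it largest. In the plane the problem reduces to one
for holomorphic functions, and the maximum $\beta^2=1/2$ is attained by
the disk \cite{fri,hp,cd}. For the ball in $\R^d$ one has
$\beta^2=1/d$. The best bound known to us for a general domain,
however, is $\beta^2\leqslant1/2$ in every dimension \cite{bcdg}.
Whether the ball is optimal for $d\geqslant3$ is a question which we
recall from lectures by Costabel, and which to our knowledge has
remained open.

In this paper we answer it affirmatively, as the first case of an
inequality for the whole spectrum. If
$\beta^2=\s_1\leqslant\s_2\leqslant\ldots$ are the Cosserat
eigenvalues, then every sum $\s_1+\dots+\s_k$ is maximized by the ball,
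see Theorem~\ref{th1} below. For instance, any bounded domain in $\R^3$
satisfies
\begin{equation}\label{1.2}
\s_1\leqslant\frac13,\qquad
\s_1+\s_2+\dots+\s_{l(l+2)}\leqslant\frac{l(l+1)}{2},\quad
l=1,2,\ldots,
\end{equation}
and all these inequalities are equalities for the ball.

Our trial functions are the harmonic polynomials of degree at most $l$.
The difficulty is that the energy of each of them involves the solution
of a Dirichlet problem in $\Om$, and cannot be computed. The sum of the
energies, on the other hand, turns out to be bounded by a dimension
count. After passing to vector-valued functions, the Cosserat operator
becomes a compression of an orthogonal projection, and this projection
annihilates the polynomial solutions of the Dirac equation. There are
exactly enough such solutions to give the value for the ball. The
boundary plays no role in this argument, so it may be arbitrary.

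Sums cannot be replaced by individual eigenvalues: for $d\geqslant3$,
the eigenvalue $\s_d$ of a slightly deformed ball can be larger than
that of the ball, see Example~\ref{ex2}. We also note that we settle
the cases of equality only for $k\leqslant d$.

Several ingredients are classical. The splitting of $L^2$ into
solutions of the Dirac equation and the image of $H_0^1$ under the
Dirac operator, and its use for the pressure in the Stokes problem, are
due to G\"urlebeck and Spr\"o\ss ig \cite{gs}. The count of polynomial
solutions is standard in Clifford analysis \cite{bds}. For $l=1$ our
trace estimate is equivalent to the $d$-dimensional form of Nicolai's
inequality for the torsional rigidity \cite{nic,ps}, so the bound on
$\beta$ alone also has an elementary proof, which we give in
Section~\ref{proof2}. The closest analogues we know concern
electrostatics: Ritter's sum rule for the eigenvalues of ellipsoids
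\cite{rit}, and the characterization of ellipsoids by equality in a
trace bound for the polarization tensor \cite{km}. What we believe to
be new is the trace estimate on harmonic polynomials of arbitrary
degree in an arbitrary domain, and the isoperimetric inequalities which
follow from it.

Section~\ref{results} contains the precise statements. The inequality
for sums and its corollary are proved in Section~\ref{proof1}. In
Section~\ref{proof2} we treat the cases of equality and give a
quantitative bound for $\beta$. Ellipsoids and thin domains are
discussed in the final section.

\section{Statement of results}\label{results}

Let $\Om\subset\R^d$, $d\geqslant2$, be a bounded connected open set.
All functions are real, and $(\cdot,\cdot)$ and $\|\cdot\|$ stand for
the inner product and the norm in $L^2(\Om)$, for scalar and
vector-valued functions alike. Let $G:H^{-1}(\Om)\to H_0^1(\Om)$ be the
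inverse of $-\Delta$. The Cosserat operator is
\[
S:L^2(\Om)\to L^2(\Om),\qquad Sp:=-\dv G\nabla p .
\]
It is bounded and self-adjoint, it annihilates the constants, and
\begin{equation}\label{2.1}
(Sp,p)=\sum_{i=1}^d\|\nabla G\p_ip\|^2
=\sup_{0\neq v\in H_0^1(\Om;\R^d)}
\frac{(p,\dv v)^2}{\|\nabla v\|^2}.
\end{equation}
If $Sp=\s p$ with $\s\neq0$, then $u=G\nabla p$ solves the problem
considered by the Cosserats, namely $\Delta u-\s^{-1}\nabla\dv u=0$ in
$\Om$, $u=0$ on $\p\Om$.

The operator $S$ is not compact, and we define the Cosserat eigenvalues
by the min-max formula
\begin{equation}\label{2.2}
\s_j(\Om):=\inf_{L}\,\max_{0\neq p\in L}\frac{(Sp,p)}{\|p\|^2},
\end{equation}
where $L$ runs over the $j$-dimensional spaces of functions with zero
mean. Thus $\s_j(\Om)$ is either the $j$-th eigenvalue of $S$ on such
functions, counted with multiplicity, or the bottom of its essential
spectrum. By (\ref{1.1}) and (\ref{2.1}) we have
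$\s_1(\Om)=\beta(\Om)^2$. These numbers are invariant under rigid
motions and dilations.

For $l\geqslant0$ we denote
\begin{equation}\label{2.3}
b_l:=\binom{l+d-2}{d-1},\qquad
n_l:=\binom{l+d-1}{d-1}+b_l-1,
\end{equation}
so that $b_0=n_0=0$, $b_1=1$ and $n_1=d$. For a ball $B$ one has
\begin{equation}\label{2.4}
\s_j(B)=\frac{l}{2l+d-2},\qquad n_{l-1}<j\leqslant n_l,\quad
l\geqslant1.
\end{equation}
This formula is classical, and we rederive it in Lemma~\ref{lm3.4}.

Our principal result reads as follows.

\begin{theorem}\label{th1}
For every bounded domain $\Om\subset\R^d$ and every $k\geqslant1$,
\begin{equation}\label{2.5}
\sum_{j=1}^k\s_j(\Om)\leqslant\sum_{j=1}^k\s_j(B).
\end{equation}
For $k=n_l$ the right hand side equals $b_l$. In particular,
$\beta(\Om)\leqslant\beta(B)=d^{-1/2}$.
\end{theorem}

We say that $\Om$ coincides with a domain $E$ up to a polar set if
$\Om\subset E$ and $H_0^1(\Om)=H_0^1(E)$. In this case $E\setminus\Om$
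has measure zero, and the two domains have the same Cosserat operator.
The second theorem describes the extremal domains for the first
$d$ sums, and shows that a domain whose inf-sup constant is almost
optimal is close to a ball.

\begin{theorem}\label{th2}
Let $\Om\subset\R^d$ be a bounded domain.
\begin{enumerate}[\rm(i)]
\item If $1\leqslant k<d$, then equality holds in (\ref{2.5}) if and
only if $\Om$ coincides with a ball up to a polar set. If equality
holds for $k=d$, then $\Om$ coincides with an ellipsoid up to a polar
set.
\item Let $B$ be the ball with the same volume and centroid as $\Om$,
and let $a:=|\Om\setminus B|/|\Om|$. Then
\begin{equation}\label{2.6}
\frac{1}{\beta(\Om)^2}\geqslant d+\frac{2(d+2)}{d}\,a^2 .
\end{equation}
\end{enumerate}
\end{theorem}

Ellipsoids do occur in part (i): for $d\geqslant3$ all ellipsoids
sufficiently close to a ball give equality for $k=d$, see
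Example~\ref{ex2}. We do not know whether a domain other than an
ellipsoid can give equality for a larger value of $k$.

Since (\ref{2.5}) holds for all $k$ at once, it extends to convex
functions of the eigenvalues. It also shows that the bound $1/2$ is
never reached in higher dimensions, by any of the eigenvalues.

\begin{cor}\label{cor}
Let $\Om\subset\R^d$ be a bounded domain.
\begin{enumerate}[\rm(i)]
\item If $F:[0,1]\to\R$ is convex and non-increasing, then
\[
\sum_{j=1}^kF(\s_j(\Om))\geqslant\sum_{j=1}^kF(\s_j(B)),\qquad
k\geqslant1.
\]
\item If $d\geqslant3$, then $\s_k(\Om)<1/2$ for every $k$. If $d=3$,
then
\[
\s_k(\Om)\leqslant\frac12-\frac1{8k-2}.
\]
\end{enumerate}
\end{cor}

For smooth domains the essential spectrum of $S$ consists of the points
$1/2$ and $1$ \cite{mik,cro}. Part (ii) then says that for
$d\geqslant3$ infinitely many eigenvalues lie below $1/2$, whatever the
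geometry and the topology of the domain. Taking $F(t)=(1/2-t)_+^r$ with
$r\geqslant1$ in part (i), we see that the ball minimizes each of the
sums $\sum_j(1/2-\s_j)_+^r$.

\section{Proof of Theorem~\ref{th1}}\label{proof1}

Let $\gamma_1,\dots,\gamma_d$ be real symmetric $s\times s$ matrices
such that
\begin{equation}\label{3.1}
\gamma_i\gamma_j+\gamma_j\gamma_i=2\delta_{ij}I .
\end{equation}
For example, one can take $s=2^d$, identify $\R^s$ with the exterior
algebra of $\R^d$, and let $\gamma_i$ be the sum of the exterior
multiplication by the $i$-th basis vector and its adjoint. We introduce
the Dirac operator
\[
D:=\sum_{i=1}^d\gamma_i\p_i,
\]
which acts on $\R^s$-valued functions and satisfies $D^2=\Delta$.
Integration by parts gives
\begin{equation}\label{3.2}
\|D\phi\|^2=-(D^2\phi,\phi)=\|\nabla\phi\|^2
\end{equation}
for $\phi\in C_0^\infty(\Om;\R^s)$. By density
$\|D\phi\|=\|\nabla\phi\|$ on $H_0^1(\Om;\R^s)$. In view of the
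Poincar\'e inequality, $DH_0^1(\Om;\R^s)$ is therefore a closed
subspace of $L^2(\Om;\R^s)$. We denote by $Q$ the orthogonal projection
onto this subspace.

\begin{lemma}\label{lm3.1}
A function $U\in L^2(\Om;\R^s)$ satisfies $QU=0$ if and only if $DU=0$
in $\Om$. For every $p\in L^2(\Om)$ and every unit vector $f\in\R^s$,
\begin{equation}\label{3.3}
\|Q(pf)\|^2=(Sp,p).
\end{equation}
\end{lemma}

\begin{proof}
The identity $QU=0$ means that $(U,D\phi)=0$ for all
$\phi\in C_0^\infty(\Om;\R^s)$. As the matrices $\gamma_i$ are
symmetric, this is the equation $DU=0$ in the sense of distributions.

By the same symmetry and (\ref{3.1}),
\[
\gamma_if\cdot\gamma_jf
=\tfrac12\,f\cdot(\gamma_i\gamma_j+\gamma_j\gamma_i)f=\delta_{ij},
\]
so that the vectors $\gamma_1f,\dots,\gamma_df$ are orthonormal. To a
function $\phi\in H_0^1(\Om;\R^s)$ we associate the field
$v\in H_0^1(\Om;\R^d)$ with components $v_i:=\gamma_if\cdot\phi$. Then
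\[
(pf,D\phi)=(p,\dv v),\qquad
\|\nabla v\|\leqslant\|\nabla\phi\|=\|D\phi\|.
\]
Every field $v\in H_0^1(\Om;\R^d)$ arises in this way from
$\phi=\sum_iv_i\gamma_if$, and for this $\phi$ the last inequality is
an equality. Hence
\[
\|Q(pf)\|^2=\sup_{\phi\neq0}\frac{(pf,D\phi)^2}{\|D\phi\|^2}
=\sup_{v\neq0}\frac{(p,\dv v)^2}{\|\nabla v\|^2},
\]
and (\ref{3.3}) follows from (\ref{2.1}).
\end{proof}

In particular $0\leqslant S\leqslant1$, and all the numbers $\s_j(\Om)$
lie in $[0,1]$.

Let $\cP_l$ be the space of polynomials of degree at most $l$ on
$\R^d$, with $\cP_l=\{0\}$ for $l<0$, and let $\cH_l\subset\cP_l$ be
the subspace of harmonic polynomials. We put
\[
\cM_l:=\{U\in\cP_l\otimes\R^s:\ DU=0\}.
\]
Since $D^2=\Delta$, we have $\cM_l\subset\cH_l\otimes\R^s$. A
polynomial is determined by its restriction to $\Om$, so we may regard
these spaces as subspaces of $L^2(\Om)$ and $L^2(\Om;\R^s)$.

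\begin{lemma}\label{lm3.2}
The space $\cH_l$ has dimension $n_l+1$, and $\cM_l$ has codimension
$sb_l$ in $\cH_l\otimes\R^s$.
\end{lemma}

\begin{proof}
The Laplacian maps $\cP_l$ onto $\cP_{l-2}$, see for instance
\cite[Ch.~5]{abr}. Since
$\dim\cP_l-\dim\cP_{l-1}=\binom{l+d-1}{d-1}$, we obtain
\[
\dim\cH_l=\dim\cP_l-\dim\cP_{l-2}=\binom{l+d-1}{d-1}+b_l=n_l+1 .
\]
Any element of $\cP_{l-1}\otimes\R^s$ can be written as
$\Delta\Phi=D(D\Phi)$ with $\Phi\in\cP_{l+1}\otimes\R^s$. Thus $D$ maps
$\cP_l\otimes\R^s$ onto $\cP_{l-1}\otimes\R^s$, and
$\dim\cM_l=s\binom{l+d-1}{d-1}$. Subtracting this from $s\dim\cH_l$
gives $sb_l$.
\end{proof}

The two lemmas combine to give the trace estimate on which the theorem
rests.

\begin{lemma}\label{lm3.3}
If $p_0,\dots,p_{n_l}$ is a basis of $\cH_l$ which is orthonormal in
$L^2(\Om)$, then
\begin{equation}\label{3.4}
\sum_{j=0}^{n_l}(Sp_j,p_j)\leqslant b_l .
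\end{equation}
\end{lemma}

\begin{proof}
Let $f_1,\dots,f_s$ be an orthonormal basis of $\R^s$. The functions
$p_jf_m$ form an orthonormal basis of $\cH_l\otimes\R^s$, and by
(\ref{3.3})
\begin{equation}\label{3.5}
s\sum_{j=0}^{n_l}(Sp_j,p_j)=\sum_{j=0}^{n_l}\sum_{m=1}^s\|Q(p_jf_m)\|^2 .
\end{equation}
The right hand side is the squared Hilbert--Schmidt norm of the
restriction of $Q$ to $\cH_l\otimes\R^s$, and it may be computed in any
other orthonormal basis of this space. We choose one which extends a
basis of $\cM_l$. By Lemma~\ref{lm3.1}, the elements of $\cM_l$
contribute nothing. By Lemma~\ref{lm3.2}, there are $sb_l$ remaining
basis vectors, and each of them contributes at most one because $Q$ is
an orthogonal projection.
\end{proof}

It remains to compare the bound (\ref{3.4}) with the spectrum of the
ball.

\begin{lemma}\label{lm3.4}
The formula (\ref{2.4}) holds, and
$\sum_{j=1}^{n_l}\s_j(B)=b_l$ for every $l\geqslant 0$.
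\end{lemma}

\begin{proof}
Let $B$ be the unit ball, and let $p$ be a homogeneous harmonic
polynomial of degree $l\geqslant1$. Each $\p_ip$ is harmonic and
homogeneous of degree $l-1$, so that
$\Delta(|x|^2\p_ip)=2(2l+d-2)\p_ip$. Consequently
\[
G\nabla p=\frac{(1-|x|^2)\nabla p}{2(2l+d-2)},\qquad
Sp=\frac{x\cdot\nabla p}{2l+d-2}=\frac{l}{2l+d-2}\,p .
\]
The harmonic polynomials are dense in the space of harmonic functions
in $L^2(B)$. By Weyl's lemma, the orthogonal complement of this space
is the closure of $\Delta C_0^\infty(B)$. There $S$ is the identity,
since $G\nabla\Delta\varphi=-\nabla\varphi$ for
$\varphi\in C_0^\infty(B)$. The numbers $l/(2l+d-2)$ are non-decreasing
in $l$ and less than one, and the homogeneous harmonic polynomials of
degree $l$ form a space of dimension $n_l-n_{l-1}$. This proves
(\ref{2.4}).

By (\ref{2.3}) and Pascal's rule,
\[
n_l-n_{l-1}=\binom{l+d-2}{d-2}+\binom{l+d-3}{d-2}
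=\frac{2l+d-2}{l}\binom{l+d-3}{d-2}.
\]
The eigenvalues with $n_{l-1}<j\leqslant n_l$ thus add up to
$\binom{l+d-3}{d-2}=b_l-b_{l-1}$, and the second claim follows.
\end{proof}

We can now prove (\ref{2.5}). In Lemma~\ref{lm3.3} we take $p_0$ to be
constant. Then $Sp_0=0$, and $p_1,\dots,p_{n_l}$ span an
$n_l$-dimensional space of functions with zero mean. By (\ref{2.2}),
the $j$-th eigenvalue of the compression of $S$ to this space is not
less than $\s_j(\Om)$. Taking the trace of the compression, we arrive
at
\begin{equation}\label{3.6}
\sum_{j=1}^{n_l}\s_j(\Om)\leqslant b_l=\sum_{j=1}^{n_l}\s_j(B),\qquad
l\geqslant0 .
\end{equation}
Since the sequence $\s_j(\Om)$ is non-decreasing, the left hand side of
(\ref{2.5}) is a convex function of $k\geqslant0$. By (\ref{2.4}), the
right hand side is an affine function of $k$ for
$n_{l-1}\leqslant k\leqslant n_l$. The inequality holds at both ends of
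this range by (\ref{3.6}), and hence throughout it. Theorem~\ref{th1}
is proved.

\begin{proof}[Proof of Corollary~\ref{cor}]
Denote by $\delta_j\geqslant0$ the difference between the right and the
left hand sides of (\ref{2.5}) with $k=j$, and let $\delta_0:=0$. Let
$-c_j$ be the right derivative of $F$ at $\s_j(B)\in(0,1)$. Then
$c_1\geqslant c_2\geqslant\ldots\geqslant0$. By convexity and summation
by parts,
\begin{align*}
\sum_{j=1}^k\big(F(\s_j(\Om))-F(\s_j(B))\big)
&\geqslant\sum_{j=1}^kc_j(\delta_j-\delta_{j-1})\\
&=c_k\delta_k+\sum_{j=1}^{k-1}(c_j-c_{j+1})\delta_j\geqslant0,
\end{align*}
which is part (i).

It follows from (\ref{2.3}) and (\ref{3.6}) that
\[
\sum_{j=1}^{n_l}\big(1-2\s_j(\Om)\big)\geqslant n_l-2b_l
=\binom{l+d-2}{d-2}-1 .
\]
Let $n_l\geqslant k$. We bound the first $k-1$ terms of the sum by one
and the remaining ones by $1-2\s_k(\Om)$, which gives
\[
(n_l-k+1)\big(1-2\s_k(\Om)\big)\geqslant\binom{l+d-2}{d-2}-k .
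\]
If $d\geqslant3$, the right hand side is positive for large $l$. If
$d=3$, we have $n_l=l(l+2)$, and the choice $l=2k-1$ yields
$(4k^2-k)(1-2\s_k(\Om))\geqslant k$. This proves part (ii).
\end{proof}

\section{Proof of Theorem~\ref{th2}}\label{proof2}

We place the origin at the centroid of $\Om$ and direct the axes so
that
\[
\int_\Om x_ix_j\di x=I_i\delta_{ij},\qquad
I_1\geqslant\ldots\geqslant I_d>0 .
\]
Let $w:=G1$ be the torsion function, which is positive in $\Om$, and
let
\[
T:=\int_\Om w\di x=\|\nabla w\|^2
\]
be the torsional rigidity. For a linear function $p=\xi\cdot x$ we have
$G\nabla p=w\xi$, and so $(Sp,p)=T|\xi|^2$ by (\ref{2.1}). Such
functions have zero mean. Applying (\ref{2.2}) to the span of
$x_1,\dots,x_j$, we get
\begin{equation}\label{4.1}
\s_j(\Om)\leqslant\frac{T}{I_j},\qquad j=1,\dots,d .
\end{equation}

The next lemma is Nicolai's inequality together with its case of
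equality. We include the proof because no regularity of $\p\Om$ is
assumed.

\begin{lemma}\label{lm4.1}
Let $\theta:=\big(I_1^{-1}+\dots+I_d^{-1}\big)^{-1}$. Then
$T\leqslant\theta$. If $T=\theta$, then $\Om$ coincides up to a polar
set with an ellipsoid whose semi-axes are proportional to
$I_1^{1/2},\dots,I_d^{1/2}$.
\end{lemma}

\begin{proof}
The field $X:=\theta\,(x_1/I_1,\dots,x_d/I_d)$ satisfies $\dv X=1$ and
$\|X\|^2=\theta$. As $w\in H_0^1(\Om)$, we have $(\nabla w,X)=-T$, and
therefore
\[
0\leqslant\|\nabla w+X\|^2=\theta-T .
\]

Suppose that $T=\theta$. Then $\nabla w=-X$, and since $\Om$ is
connected, $w$ is the restriction to $\Om$ of a polynomial
\[
q(x)=c-\frac{\theta}{2}\sum_{i=1}^d\frac{x_i^2}{I_i}.
\]
The positivity of $w$ implies that $c>0$ and that $\Om$ is contained in
the ellipsoid $E:=\{q>0\}$. We extend $w$ by zero. The function $w/q$
belongs to $H^1_{\mathrm{loc}}(E)$ and takes only the values $0$ and
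$1$. Its gradient thus vanishes almost everywhere, and so $w=q$ almost
everywhere in $E$. Any $\varphi\in C_0^\infty(E)$ can now be written as
$\varphi=(\varphi/q)w$ with $\varphi/q\in C_0^\infty(\R^d)$, which
shows that $\varphi\in H_0^1(\Om)$. Hence $H_0^1(E)=H_0^1(\Om)$.
\end{proof}

Let us prove part (i). By (\ref{4.1}), Lemma~\ref{lm4.1} and the
monotonicity of the sequence $\s_j(\Om)$, for $k\leqslant d$ we have
\begin{equation}\label{4.2}
\frac1k\sum_{j=1}^k\s_j(\Om)\leqslant\frac1d\sum_{j=1}^d\s_j(\Om)
\leqslant\frac{T}{d\,\theta}\leqslant\frac1d .
\end{equation}
If equality holds in (\ref{2.5}), the left hand side of (\ref{4.2}) is
$1/d$. Then $T=\theta$, and $\Om$ coincides with an ellipsoid up to a
polar set. If moreover $k<d$, equality in the first step of (\ref{4.2})
forces $\s_1(\Om)=\dots=\s_d(\Om)=1/d$. Now (\ref{4.1}) gives
\[
\frac1d\leqslant\frac{\theta}{I_1}
=\Big(\sum_{i=1}^d\frac{I_1}{I_i}\Big)^{-1},
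\]
which is possible only if $I_1=\dots=I_d$. The ellipsoid is then a
ball. The converse statement is clear, since removing a polar set does
not change $S$.

We turn to part (ii). After a dilation we may assume that $B$ is the
unit ball. We denote $J(\Om):=\int_\Om|x|^2\di x$, so that
$J(\Om)\leqslant dI_1$. By the Saint-Venant inequality \cite{ps}, the
torsional rigidity of a bounded domain does not exceed that of the ball
of the same volume. The torsion function of $B$ is $(1-|x|^2)/(2d)$,
and thus $T\leqslant J(B)/d^2$. Together with (\ref{4.1}), this yields
\begin{equation}\label{4.3}
\frac1{\beta(\Om)^2}\geqslant\frac{I_1}{T}\geqslant
d\,\frac{J(\Om)}{J(B)},
\end{equation}
where the left hand side is understood to be infinite if
$\beta(\Om)=0$.

The sets $\Om\setminus B$ and $B\setminus\Om$ both have volume $a|B|$.
The integral of $|x|^2$ over the first one is at least that over the
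shell $1<|x|<(1+a)^{1/d}$. The integral over the second one is at most
that over the shell $(1-a)^{1/d}<|x|<1$. Writing $r:=1+2/d$, we obtain
\[
\frac{J(\Om)}{J(B)}\geqslant1+g(a),\qquad g(t):=(1+t)^r+(1-t)^r-2 .
\]
Since $r\leqslant2$, the function $t\mapsto t^{r-2}$ is convex, and
hence $g''\geqslant2r(r-1)$ on $[0,1)$. As $g(0)=g'(0)=0$, it follows
that
\[
g(a)\geqslant r(r-1)a^2=\frac{2(d+2)}{d^2}\,a^2 .
\]
Substituting this into (\ref{4.3}), we obtain (\ref{2.6}). This
finishes the proof of Theorem~\ref{th2}.

\section{Examples}\label{examples}

We conclude with three examples. The first shows that the trace
estimate is an identity for all ellipsoids. The second shows that
ellipsoids cannot be excluded from Theorem~\ref{th2}, and that
Theorem~\ref{th1} fails for individual eigenvalues. In the third, the
first $d-1$ eigenvalues are as far below those of the ball as one
wishes.

\begin{examp}[Ellipsoids]\label{ex1}
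Let $E=\{q>0\}$, where $q=1-\sum_ix_i^2/a_i^2$. The map
$R\mapsto-\Delta(qR)$ is injective on $\cP_{l-1}$ by the maximum
principle, and hence bijective. Thus $G$ maps $\cP_{l-1}$ into
$\cP_{l+1}$. Since $\Delta Sp=\Delta p$, the space $\cH_l$ is invariant
under $S$.

In the same way, $Q=-DGD$ maps $\cH_l\otimes\R^s$ into itself. The
restriction of $Q$ to this space is an orthogonal projection with
kernel $\cM_l$, so the right hand side of (\ref{3.5}) equals $sb_l$.
Therefore (\ref{3.4}) is an equality for every $l$. The eigenvalues of
$S$ on the orthogonal complement of $\cH_{l-1}$ in $\cH_l$ have the sum
\[
b_l-b_{l-1}=\binom{l+d-3}{d-2},
\]
whatever the semi-axes. For $d=3$ this sum is $l$. For $l=1$ the
eigenfunctions are the coordinates,
\begin{equation}\label{5.1}
Sx_i=\frac{a_i^{-2}}{a_1^{-2}+\dots+a_d^{-2}}\,x_i .
\end{equation}
\end{examp}

\begin{examp}[Ellipsoids close to a ball]\label{ex2}
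Let $d\geqslant3$, and let $E=AB$ be the ellipsoid above, where $B$ is
the unit ball and $A=\operatorname{diag}(a_1,\dots,a_d)$. Denote by
$\kappa$ the ratio of the largest semi-axis to the smallest. The
substitution $p\mapsto p\circ A^{-1}$, $v\mapsto Av\circ A^{-1}$
commutes with the divergence and increases $|\nabla v|$ by a factor of
at most $\kappa$. By (\ref{2.1}), (\ref{2.2}) and (\ref{2.4}),
\[
\s_{d+1}(E)\geqslant\kappa^{-2}\s_{d+1}(B)=\frac{2}{\kappa^2(d+2)} .
\]
The eigenvalues in (\ref{5.1}) do not exceed $\kappa^2/d$. If
\[
1<\kappa^4<\frac{2d}{d+2},
\]
they are thus the first $d$ Cosserat eigenvalues of $E$. They are not
all equal and their sum is one, so that
\[
\s_1(E)+\dots+\s_d(E)=1,\qquad \s_d(E)>\frac1d=\s_d(B).
\]
\end{examp}

\begin{examp}[Thin domains]\label{ex3}
Let $\omega\subset\R^{d-1}$ be a bounded domain, and let $h_\pm$ be
bounded continuous functions on $\omega$ with $H:=h_++h_->0$. Consider
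\[
\Om_\e:=\{(y,z):\ y\in\omega,\ -\e h_-(y)<z<\e h_+(y)\}.
\]
The torsional rigidity is the supremum of
$2\int\varphi-\int|\nabla\varphi|^2$ over $H_0^1(\Om_\e)$. Keeping only
the derivative in $z$ and maximizing on each vertical segment, we find
that $T\leqslant\frac{\e^3}{12}\int_\omega H^3\di y$. Let
$J_1\geqslant\ldots\geqslant J_{d-1}$ be the principal second moments
of the measure $H\di y$ about its centroid. Using affine functions of
$y$ with zero mean as in (\ref{4.1}), we obtain
\[
\s_j(\Om_\e)\leqslant\frac{\e^2}{12J_j}\int_\omega H^3\di y,\qquad
j=1,\dots,d-1 .
\]
In particular, no positive lower bound complements (\ref{2.5}) for
$k<d$.
\end{examp}

\end{document}
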